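\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hb}{\hat\beta}
\newcommand{\hg}{\hat\gamma}
\newcommand{\SHI}{\mathit{SHI}}
\newcommand{\SFH}{\mathit{SFH}}
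\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\PD}{PD}

\title{The Kronheimer--Mrowka conjecture and \\ the triple intersection form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that sutured instanton homology and sutured Heegaard Floer homology, with complex coefficients, do not always have the same dimension. This disproves a conjecture of Kronheimer and Mrowka. We first prove that the homology action on the instanton side satisfies a cubic relation involving the triple intersection form. Using Bruhat orders of types $A$ and $B$, we then construct a sutured manifold whose Heegaard Floer homology violates this relation. Finally, we show that the violation can be read off from total dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

% ====================================================
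\section{Introduction}
% ====================================================

Heegaard Floer homology began as a symplectic model for Seiberg--Witten theory, and much of it has since been turned into algebra. Nice diagrams make it combinatorial \cite{SW}, and Lauda and Manion showed that bordered algebras used to compute knot Floer homology are flat deformations of algebras from category $\mathcal{O}$ \cite{LM}. One aim of this program is to understand four-dimensional gauge theory by such means. For Donaldson theory, this hope rests on a conjectured isomorphism between instanton and Heegaard Floer homology. We show that in general there is no such isomorphism.

\subsection{Floer homologies of sutured manifolds}

To a balanced sutured manifold $(M,\gamma)$, Juh\'asz assigns a Heegaard Floer group $\SFH(M,\gamma)$ \cite{J06}, and Kronheimer and Mrowka assign a complex vector space $\SHI(M,\gamma)$ defined by instantons \cite{KM10}. Kronheimer and Mrowka conjectured \cite[Conjecture 7.24]{KM10} that
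\begin{equation}\label{eq:KM}
\SHI(M,\gamma)\cong \SFH(M,\gamma)\otimes\C .
\end{equation}

The evidence is substantial. Both theories detect tautness and products \cite{J08,KM10}. Li and Ye proved that their graded Euler characteristics agree \cite{LY23}, and found an instanton counterpart of the integer surgery formula \cite{LY25}. Baldwin, Li and Ye bounded $\dim\SHI$ by the number of generators in any admissible Heegaard diagram \cite{BLY}; their introduction lists families for which \eqref{eq:KM} has been checked. Recent work develops chain-level structures on the instanton side \cite{GZ,Ye,TY}. Framed instanton homology is known to differ from Heegaard Floer homology in characteristic two \cite{Bh}, but this does not bear on \eqref{eq:KM}.

\subsection{Comparing the two theories}

From now on all Floer groups have complex coefficients unless we say otherwise.

\begin{theorem}[cf. Theorem~\ref{thm:final}]\label{thm:main}
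There is a balanced sutured manifold $(M,\gamma)$ with
\[
\dim\SHI(M,\gamma)\neq\dim\SFH(M,\gamma).
\]
\end{theorem}

The difference first appears in the module structure. Let $S_1,\dots,S_b$ be a basis of $H_2(M)$. The dual basis of $H_1(M,\partial M;\C)$ acts on either theory by anticommuting operators $\delta_1,\dots,\delta_b$. The instanton group also splits according to the eigenvalues $\lambda(S_i)$ of the operators $\mu(S_i)$.

\begin{theorem}[cf. Theorem~\ref{thm:cubic}]\label{thm:introI}
On the summand of $\SHI(M,\gamma)$ with eigenvalues $\lambda$, we have
\[
3\sum_{i<j<l}(S_i\cdot S_j\cdot S_l)\,\delta_i\delta_j\delta_l=\pm32\sum_i\lambda(S_i)\,\delta_i ,
\]
with a universal sign. In particular, if $b=3$ and $S_1\cdot S_2\cdot S_3\neq0$, then $\delta_1\delta_2\delta_3=0$ on $\SHI(M,\gamma)$.
\end{theorem}

\begin{theorem}[cf. Theorem~\ref{thm:example}]\label{thm:introHF}
There is a connected balanced sutured manifold with $b=3$ and $S_1\cdot S_2\cdot S_3=\pm2$ such that $\delta_1\delta_2\delta_3\neq0$ on its sutured Heegaard Floer homology.
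\end{theorem}

Together these theorems rule out an isomorphism of modules. The conjecture asks only for an isomorphism of vector spaces. In Section~\ref{sec:dims} we therefore convert the product $\delta_1\delta_2\delta_3$ into a single bypass map, whose rank is determined by three total dimensions.

\subsection{Applications and scope}

Theorem~\ref{thm:main} gives a null-homologous knot in a closed $3$-manifold whose instanton and Heegaard knot homologies differ in some Alexander grading (Corollary~\ref{cor:knots}). Our manifolds are very large. The proof shows that one of five sutured manifolds is a counterexample, and we do not compute their homologies. The mechanism needs a nonzero triple intersection form, so it says nothing about rational homology spheres or about links in $S^3$. We also do not decide whether the total dimensions of $I^\#(Y)$ and $\widehat{HF}(Y)$ can differ for closed $Y$.

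\subsection*{Sources of the ideas}

The function $a(u)$ of Section~\ref{sec:period} is a Seiberg--Witten period, and Theorem~\ref{thm:introI} was suggested by the $u$-plane formulas of Moore--Witten and Mari\~no--Moore \cite{MW,MM}. The proof uses no physics. It rests on Mu\~noz's ring \cite{Mu}, treated by a generating function in the manner of Zagier \cite{Za}. The complex $\E$ of Section~\ref{sec:double} is a version of the complex of positive domains of Manolescu and Sarkar \cite{MS}. The twisted double was suggested by the relation between conjugation and the elliptic involution in \cite{HRW}. Lemma~\ref{lem:window} adapts the winding argument for large surgeries \cite{OS}, and Lemma~\ref{lem:stable} adapts arguments of Li and Ye \cite{LY22}. Lemma~\ref{lem:merge} is a computation in Honda's contact category of the disk.

% ====================================================
\section{Instanton homology}
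% ====================================================

\subsection{Operators and closures}\label{sec:ops}

Let $Y$ be a closed oriented $3$-manifold with a $U(2)$-bundle whose determinant $w$ has odd degree on some surface. Write $I(Y)$ for its instanton homology. The operators $\mu(h)=-\frac14p_1/h$, for $h\in H_*(Y)$, commute in the graded sense. We collect them into one element
\[
\bu=u+\psi+\sigma+m\in\End I(Y)\otimes H^*(Y),
\]
whose terms have degrees $0,1,2,3$ in $H^*(Y)$. Thus $u=\mu(\mathrm{pt})$. For a polynomial $a$, put $a[h]=\langle a(\bu),h\rangle$.

We have $m=0$. Indeed, $\mu([Y])$ is proportional to the spectral flow class. It can therefore be represented by a cocycle giving the same weight to every trajectory of index one, and the resulting chain map is a multiple of the differential.

Now let $(Y,R)$ be a closure of a connected sutured manifold $(M,\gamma)$. Then $\SHI(M,\gamma)=I(Y|R)$ is the generalized eigenspace of $\mu(R)$ for the eigenvalue $2g(R)-2$. It splits into simultaneous generalized eigenspaces indexed by homomorphisms $\lambda\colon H_2(Y)\to2\Z$ \cite[Section 7]{KM10}.

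By excision, we may make the following choices without changing this group or the action of loops and surfaces in $M$. The genus $g(R)$ is even and at least $4$. The gluing map fixes a nonseparating curve $c$ of the auxiliary surface. The bundle $w$ is odd on $R$ and on the torus $c\times S^1$.

Loops on $R$ and on $c\times S^1$ act by zero, because $I(R\times S^1|R)$ and $I(T^3)$ are each supported in one parity. These loops generate $H_1(Y\setminus M)$. Hence, on $I(Y|R)$,
\begin{equation}\label{eq:psi}
\psi=\sum_i\delta_i\otimes\PD[S_i].
\end{equation}

\subsection{Mu\~noz's ring}

Let $\Sigma_g$ be a closed surface of genus $g$ with a bundle of odd degree. On $I(\Sigma_g\times S^1)$, Mu\~noz's generators are
\[
\ha=2\mu(\Sigma_g),\qquad \hb=-4u,\qquad \hg=\langle\psi^2,[\Sigma_g]\rangle .
\]
Define $\zeta_0=1$ and
\[
\zeta_{n+1}=\ha\zeta_n+n^2\bigl(\hb+(-1)^n8\bigr)\zeta_{n-1}+2n(n-1)\hg\zeta_{n-2}.
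\]
Fix an odd integer $k$, and let $\A_g\subset I(\Sigma_g\times S^1)$ be the generalized eigenspace of $\mu(\Sigma_g)$ for $2k$. Since $k$ is odd, this is a summand of the ring studied by Mu\~noz; see the proof of \cite[Proposition 7.1]{KM10}. Write $\Lambda^j_0$ for the primitive part of $\Lambda^jH_1(\Sigma_g;\C)$.

\begin{theorem}[Mu\~noz \cite{Mu}]\label{thm:munoz}
The $\mu$-operators generate $\A_g$ from the relative invariant of $\Sigma_g\times D^2$, and
\[
\A_g=\bigoplus_j\Lambda_0^j\otimes A_{g-j},
\]
where $A_r$ is a quotient of $\C[\ha,\hb,\hg]$ depending only on $r$ and $k$. In $A_r$, the elements $\ha-4k$, $\hb+8$ and $\hg$ are nilpotent, and $\zeta_n=0$ for $n\geq r$. Multiplication by $\hg$ is a well-defined injection $A_r\to A_{r+1}$.
\end{theorem}

The last assertion comes from two properties of Mu\~noz's ideals $J_r$: we have $\hg J_r\subset J_{r+1}$, and the monomials in $\ha,\hb,\hg$ with fewer than $r$ factors form a basis modulo $J_r$.

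If $\Sigma_g\subset Y$ has $w\cdot\Sigma_g$ odd, then every relation in $\A_g$ holds on the corresponding generalized eigenspace of $I(Y)$. This follows by stretching the neck around $\Sigma_g\times D^2\subset Y\times[0,1]$. For example, $u=2$ on $I(Y|R)$.

\subsection{A period}\label{sec:period}

The operator $\mu(\Sigma_g)$ is not semisimple in general, but it has a universal correction which is.

\begin{proposition}\label{prop:period}
There is a power series $a$ in $u-2$, independent of $g$ and $k$, such that $a[\Sigma_g]=2k$ on $\A_g$. It satisfies
\[
a'(2)=1,\qquad a''(2)=-\tfrac1{16},\qquad a'''(2)=\tfrac9{512}.
\]
\end{proposition}

\begin{proof}
Put $b_\pm=\hb\pm8$, and let $E$ and $O$ be the even and odd parts of the polynomial $\sum\zeta_nt^n/n!\in A_g[t]$. The recursion says that
\[
(1-b_+t^2)O'-b_+tO=(\ha+2\hg t^2)E,\qquad (1-b_-t^2)E'-b_-tE=(\ha+2\hg t^2)O.
\]
Set $y=\sqrt{(1-b_+t^2)(1-b_-t^2)}$ and $H=\sqrt{1-b_-t^2}\,E+\sqrt{1-b_+t^2}\,O$. Then
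\[
H(0)=1,\qquad H'=(\ha+2\hg t^2)H/y .
\]
Since $b_+$ and $b_-+16$ are nilpotent, the only branch points are $\pm i/4$. The unit circle encloses both, so $H$ is single-valued on it. As $H$ is invertible, the integral
\[
\oint_{|t|=1}(\ha+2\hg t^2)\frac{dt}{y}\in A_g
\]
has exponential $1$. It is therefore a scalar.

Let $\omega(\hb)=\oint dt/y$. Direct differentiation gives $2\,\partial_{\hb}(1/y)=\partial_t(t^3/y)-t^2/y$, so the scalar above equals $\omega\ha-4\omega'\hg$. Define $a$ by $a(2)=0$ and $a'(u)=\omega(-4u)/\omega(-8)$. Then
\[
a[\Sigma_g]=\tfrac12\bigl(a'(u)\ha+a''(u)\hg\bigr)=\frac{\omega\ha-4\omega'\hg}{2\omega(-8)}
\]
is a scalar. Reducing modulo nilpotents shows that it equals $2k$.

Finally, put $x=(2-u)/4$ and $c_n=4^{-n}\binom{2n}{n}$. Expanding both square roots on the unit circle gives
\[
a'(u)=(1-x)^{-1/2}\sum_{n\geq0}c_n^2\Bigl(\frac{x}{x-1}\Bigr)^n=1+\frac x4+\frac{9x^2}{64}+\cdots. \qedhere
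\]
\end{proof}

Only finitely many genera occur in any argument below, so we replace $a$ by a Taylor polynomial of high degree.

% ====================================================
\section{A cubic relation in sutured instanton homology}
% ====================================================

A closure $Y$ is swept out by a loop of surfaces homologous to $R$, and $a[\,\cdot\,]-2k$ is null-homotopic on each of them. We will show that the null-homotopies can be chosen canonically, and deduce that $a[Y]=0$.

\subsection{Insertions at the chain level}

Let $U$ be a compact connected oriented $3$-manifold with a bundle that is odd on some closed surface. If $\partial U\neq\varnothing$, let $C(U)$ be the Floer complex of the double $\partial(U\times[0,1])$. If $U$ is closed, let $C(U)$ be the endomorphism complex of its Floer complex. We grade $C(U)$ modulo $2$ so that the relative invariant of $U\times[0,1]$ is even.

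Let $L(U)$ be the complex of smooth chains of dimension at least $3$, together with the $2$-cycles. Let $\W(U)$ be the tensor algebra on two copies of $L(U)$, with letters written $\mu[\tau]$ and $a[\tau]$. Its homology is the tensor algebra on two copies of $H_2(U)\oplus H_3(U)$.

\begin{proposition}\label{prop:chain}
There is a chain map $\rho_U\colon\W(U)\to C(U)$ which, on homology, sends a word to the corresponding product of operators applied to the relative invariant. An embedding $U\subset U'$ induces a map $\Cone(\rho_U)\to\Cone(\rho_{U'})$ which is the inclusion on $\W$ and the cobordism map on $C$. Up to homotopies with zero $\W$-component, these maps are independent of choices and compatible with composition. Isotopic embeddings induce the same map on homology.
\end{proposition}

\begin{proof}
We combine the usual construction of $\mu$-operators \cite[Section 7.3]{Do} with families of metrics \cite[Section 3.9]{KM11}. After expanding $a$, a word becomes a combination of products of simplices $\tau_1\times\dots\times\tau_l$, where $\tau_j$ carries the $n_j$-th power of $-p_1/4$.

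Choose $\sum n_j$ disjoint intervals $J\subset(0,1)$, in order, one for each factor of $-p_1/4$. For each $J$, consider the complexified adjoint bundle over the product of $U$ with the space of irreducible connections on $U\times J$. Represent $-p_1$ by the locus where two generic sections of this bundle are dependent. Define $\rho_U$ by counting pairs, consisting of an instanton and a point of $\tau_1\times\dots\times\tau_l$, that lie on all these loci. Each locus has weight $\frac14$.

A bubble lowers the dimension of the moduli space by $8$. Because the intervals are disjoint, it affects at most one of the conditions, and each condition has codimension $4$. So there is no bubbling in cut-down spaces of dimension at most one, even in families. The ends of the one-dimensional spaces are broken trajectories and faces of the simplices, which shows that $\rho_U$ is a chain map.

For $U\subset U'$, stretch the neck around a smaller copy of $U\times[0,1]$ inside $U'\times[0,1]$. This gives the homotopy that defines the map of cones. The metrics, perturbations, sections and ordered intervals vary in contractible spaces. The remaining homotopies come from the two-parameter families that interpolate between choices, follow an isotopy, or stretch two nested necks. Every neck is admissible, so no reducibles occur.
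\end{proof}

\subsection{Canonical null-homotopies}

Fix a closure $(Y,R)$ as in Section~\ref{sec:ops}, and put $k=g(R)-1$. Cut $Y$ along $R$, and split the result into compression bodies $U_1,U_2$ along a surface $\Sigma$ of genus $G>g(R)$. In this subsection $U$ is $U_1$, $U_2$, or $\Sigma_g\times[0,1]$ with $g(R)\leq g\leq G$. Let $S$ be the generator of $H_2(U)$.

Choose a polynomial $e$ such that, on each of the finitely many Floer groups involved, $e(\mu(S))$ is the projection to the generalized eigenspace for $2k$ and $e'(\mu(S))=0$. By Proposition~\ref{prop:period}, the class
\[
z=e(\mu[S])\,\bigl(a[S]-2k\bigr)\in H_*(\W(U))
\]
is killed by $\rho_U$. Since $H_*(\W(U))$ is even, the lifts of $z$ to $H_*(\Cone\rho_U)$ form an affine space over the odd part of $H_*(C(U))$.

\begin{definition}
Let $\N(U)$ be the quotient of this affine space by the odd parts of the generalized eigenspaces of $\mu(S)$ for eigenvalues other than $2k$.
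\end{definition}

For $U=\Sigma_g\times[0,1]$ we write $\N_g$. It is an affine space over $\A_g^{\rm odd}$.

If $U_j$ has $d$ one-handles, its double is $(R\times S^1)\,\#^d(S^1\times S^2)$. The relevant eigenspace is freely generated by the relative invariant over $\Lambda^*H_1(U_j,R)$. Indeed, the exact triangle for an unknot bounds its dimension by $2^d$, while inserting all $d$ loops and attaching $3$-handles recovers the invariant of $R\times D^2$; compare \cite[Section 7]{Sc}.

Embeddings that preserve $S$ induce affine maps between the spaces $\N(U)$. We fix signs by requiring that relative invariants go to relative invariants. The choice of a bundle isomorphism over the embedding is immaterial. Two choices differ by an element of the finite group $H^1(U;\Z/2)$, which acts trivially on the vector spaces just described. It thus acts on $\N(U)$ by translations of finite order, hence trivially.

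\begin{lemma}\label{lem:fixed}
The mapping class group of $\Sigma$ fixes a point of $\N_G$.
\end{lemma}

\begin{proof}
The Torelli group acts trivially on $\A_G$, so each of its elements $\varphi$ acts on $\N_G$ by a translation $\kappa(\varphi)$. The homomorphism $\kappa$ is $Sp(2G,\Z)$-equivariant. By Johnson's theorem \cite{Jo}, the complexified abelianization of the Torelli group is $\Lambda^3_0$, through the Johnson homomorphism $\tau_0$. By Theorem~\ref{thm:munoz} and Schur's lemma, there is $p\in A_{G-3}$ with $\kappa(\varphi)=\tau_0(\varphi)\otimes p$ for all $\varphi$.

Embed $\Sigma$ in $\Sigma_{G-1}\times[0,1]$ as a level surface with a small unknotted tube. Let $x,y$ be a symplectic basis for the homology of the new handle. Let $\varphi$ drag the handle around a nonseparating simple curve $c\subset\Sigma_{G-1}$. The embedding is isotopic to its composite with $\varphi$, so the induced map $\A_G\to\A_{G-1}$ kills $\kappa(\varphi)$.

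On the other hand, $\varphi$ is a bounding pair map of genus one. If $\theta\in\Lambda^2H_1(\Sigma)$ is the symplectic element, then
\[
\pm\tau_0(\varphi)=x\wedge y\wedge c-\tfrac1{G-1}\,\theta\wedge c .
\]
The embedding kills $x$ and $y$. So $\kappa(\varphi)$ maps to a nonzero multiple of $c\otimes\hg p\in\Lambda^1_0\otimes A_{G-2}$. Hence $\hg p=0$ in $A_{G-2}$, and $p=0$ by Theorem~\ref{thm:munoz}.

The action on $\N_G$ therefore factors through $Sp(2G,\Z)$. The central element $-1$ has linear part $-1$, so it has a unique fixed point. This point is fixed by the whole group.
\end{proof}

Call this point $h_\Sigma$. Since $\A_{g(R)}=\C$, the space $\N_{g(R)}$ is a single point $h_R$.

\begin{lemma}\label{lem:agree}
The points $h_\Sigma$ and $h_R$ have the same image in $\N(U_j)$, for $j=1,2$.
\end{lemma}

\begin{proof}
There is an orientation-preserving diffeomorphism of $U_j$ that reverses the core of each one-handle. It fixes both images, by Lemma~\ref{lem:fixed}. Its linear part on $\N(U_j)$ is $-1$, so it has only one fixed point.
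\end{proof}

\subsection{The relation}

\begin{theorem}\label{thm:cubic}
On the summand of $I(Y|R)$ indexed by $\lambda$, we have $\langle\psi^3,[Y]\rangle=64\,\langle\psi\lambda,[Y]\rangle$. Consequently, Theorem~\ref{thm:introI} holds.
\end{theorem}

\begin{proof}
Represent $h_\Sigma$ and $h_R$ by cycles in the mapping cones for collars of $\Sigma$ and $R$. By Lemma~\ref{lem:agree}, their difference bounds in $\Cone(\rho_{U_j})$, up to a class in the other eigenspaces. Such a class acts as zero on $I(Y|R)$.

Let $c_j\in\W(U_j)$ be the $\W$-component of a bounding chain. Map both chains to $\Cone(\rho_Y)$, subtract, and correct by the homotopies of Proposition~\ref{prop:chain}. We find that the cycle $c_1-c_2\in\W(Y)$ acts as zero on $I(Y|R)$.

The boundary of $c_j$ is the difference between $z$ written with $\Sigma$ and $z$ written with $R$. This determines $c_j$ up to boundaries, since $\W(U_j)$ has no odd homology. So we may take $c_j$ to be the sum that changes one letter at a time, using the fundamental chain of $U_j$. Then $c_1-c_2$ acts, up to sign, as
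\[
e'(\mu(R))\,\mu([Y])\,\bigl(a[R]-2k\bigr)+e(\mu(R))\,a[Y].
\]
Hence $a[Y]=0$ on $I(Y|R)$.

Next, $H_2(Y;\C)$ is spanned by primitive classes of the form $R+2S'$. Each is represented by a connected surface on which $w$ is odd and $\lambda$ is twice an odd number. Proposition~\ref{prop:period} therefore identifies the degree two part of $a(\bu)$:
\[
\sigma+\tfrac12a''(2)\,\psi^2=\lambda .
\]
Using this and $m=0$, the degree three part of $a(\bu)$ is
\[
a''(2)\,\psi\sigma+\tfrac16a'''(2)\,\psi^3
=a''(2)\,\psi\lambda+\tfrac16\bigl(a'''(2)-3a''(2)^2\bigr)\psi^3
=-\tfrac1{16}\psi\lambda+\tfrac1{1024}\psi^3 .
\]
This proves the relation, and \eqref{eq:psi} turns it into the formula of Theorem~\ref{thm:introI}.

Suppose that $b=3$ and $S_1\cdot S_2\cdot S_3\neq0$. If all $\lambda(S_i)$ vanish, the formula says that $\delta_1\delta_2\delta_3=0$. If, say, $\lambda(S_1)\neq0$, then multiplying the formula by $\delta_2\delta_3$ gives the same conclusion.
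\end{proof}

% ====================================================
\section{Endomorphism complexes as sutured Floer complexes}
% ====================================================

\subsection{Heegaard diagrams}

Let $\Hd=(\Sigma,\ba,\bb)$ be an admissible diagram for $(M,\gamma)$. Call a region \emph{blocked} if it meets $\partial\Sigma$, and \emph{open} otherwise. Domains have multiplicity zero on blocked regions. Let $\Pi\cong H_2(M)$ be the group of periodic domains.

\begin{convention}\label{conv:signs}
We use the canonical orientations of Abouzaid and Manolescu \cite{AM}, which come from Pin structures on the two tori. Such orientations are preserved by deforming the boundary conditions and by deleting constant components. Reversing $\Sigma$ conjugates the Cauchy--Riemann problems. This changes the orientation system by the character $P\mapsto(-1)^{\operatorname{ind}(P)/2}$ of $\Pi$, where $\operatorname{ind}$ is the Maslov index.
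\end{convention}

Fix a generator $\x_0$. Let $\Po$ be the set of pairs $v=(\x,D_v)$, where $D_v$ is a domain from $\x_0$ to $\x$. Order $\Po$ by setting $v\leq v'$ when $D_{v'}-D_v\geq0$. The differential lifts to a complex $\widetilde C(\Hd)$ with basis $\Po$ and a free action of $\Pi$. Its quotient by $\Pi$ computes the summand of $\SFH(M,\gamma)$ in the ${\rm Spin}^c$ structure of $\x_0$.

The complex $\widetilde C(\Hd)$ determines the homology action of \cite{Ni}. Explicitly, let $h_i$ be linear functionals on domains whose restrictions to $\Pi$ are dual to the $S_i$. View $h_i$ as a diagonal operator on $\widetilde C(\Hd)$. Then $\delta_i$ is induced by $\partial_i=[h_i,\partial]$.

A diagram is \emph{nice} if all its open regions are bigons or rectangles. In a nice diagram, the nonnegative domains of index one are the empty embedded bigons and rectangles, and each contributes $\pm1$ to $\partial$. Every diagram can be made nice \cite{SW}, \cite[Sections 6--7]{J08}.

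In a nice diagram, each side of each curve borders a blocked region. Otherwise the regions along that side would form a component of $\Sigma\setminus\ba$ or $\Sigma\setminus\bb$ missing $\partial\Sigma$. It follows that nice diagrams are admissible. The index formula then shows that every nonzero nonnegative domain has positive index.

\subsection{Realizing subcomplexes}

A point $z\in\Sigma$ is \emph{exposed} across a curve $m$ if it is joined to $\partial\Sigma$ by an arc that crosses $m$ once and misses all other curves.

Given points $z_1,\dots,z_N$, we can expose them across distinct $\alpha$-curves. To do this, stabilize near $z_r$, and slide one foot of the new tube to a blocked region along a path missing $\bb$. We can then make the diagram nice by moving the $\beta$-curves. The fingers in that algorithm stop on entering a blocked region, so if we keep $z_r$ next to its curve it stays exposed. None of these moves crosses the $z_r$. They therefore preserve $\widetilde C$, with its filtration by the multiplicities at the $z_r$, up to equivariant filtered homotopy equivalence. The same holds with $\ba$ and $\bb$ exchanged.

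\begin{lemma}\label{lem:window}
Let $\Pi_0\subset\Pi$ consist of the periodic domains vanishing at all $z_r$. Suppose that every other periodic domain is negative at some $z_r$. Let $\widetilde C^+\subset\widetilde C(\Hd)$ be spanned by the $v$ with $D_v(z_r)\geq0$ for all $r$. Then there is a sutured manifold $X$, obtained by removing arcs from $M$, such that $H_2(X)=\Pi_0$ and the lifted complex of $X$ in one ${\rm Spin}^c$ structure is $\Pi_0$-equivariantly homotopy equivalent to $\widetilde C^+$.
\end{lemma}

\begin{proof}
Assume that the diagram is nice and that $z_r$ is exposed across $m_r\in\ba$. After these moves, $\widetilde C^+$ is defined by inequalities $D_v(z_r)\geq s_r$.

Replace $m_r$ by a spiral with $n$ turns in a thin annulus about $m_r$. One end leaves the annulus along the exposing arc. The other end leaves through a blocked region on the opposite side. Close up the spiral through a new band attached to $\partial\Sigma$. The new diagram is nice. Its new band cancels its new $2$-handle, so the underlying manifold $X$ is the complement in $M$ of the cocores of the handles for the $m_r$. A periodic domain cannot have boundary on a curve that passes through a band of its own. Thus $H_2(X)=\Pi_0$.

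Lift $\x_0$ to a generator of the new diagram. For $v\in\Po$, the boundary of $D_v$ determines a displacement along the universal cover of each $m_r$. The generators in the ${\rm Spin}^c$ structure of the lift are exactly the $\Pi_0$-orbits of those $v$ whose displaced points lie on the spirals. Choose the direction of winding and the lift so that the condition at the first end of the spiral reads $D_v(z_r)\geq s_r$. By hypothesis, finitely many orbits satisfy these conditions. For large $n$, the other ends therefore impose no condition. So the generators are as required.

Now flatten each spiral radially onto $m_r$, keeping it transverse to $\bb$. This deformation identifies the relevant Whitney disks and their determinant lines, compatibly with gluing. It takes nonnegative domains of index one to nonnegative domains of index one. Conversely, an empty embedded polygon between two of our generators persists throughout the deformation. Its holomorphic representative is always regular, so its sign is constant. Thus the differentials agree.
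\end{proof}

\subsection{A twisted double}\label{sec:double}

\begin{definition}
Let $\E(\Hd)$ be the complex of $\Pi$-equivariant endomorphisms of $\widetilde C(\Hd)$ that send each $v$ into the span of the $v'\geq v$. Its differential is the graded commutator with $\partial$.
\end{definition}

The identity and the maps $\partial_i$ are cycles in $\E(\Hd)$.

\begin{proposition}\label{prop:double}
Suppose that $\operatorname{ind}(P)$ is divisible by $4$ for every $P\in\Pi$. Then there is a connected sutured manifold $X$ with $H_2(X)\cong\Pi$, whose triple intersection form is twice that of $M$, such that $H_*(\E(\Hd))$ is a summand of $\SFH(X)$. On this summand, $\delta_i$ acts by composition with $\partial_i$.
\end{proposition}

\begin{proof}
Put a point $z_r$ in each open region of $\Hd$. Let $\Hd'=(-\Sigma,\ba,\bb)$, with corresponding points $z'_r$. By Convention~\ref{conv:signs}, the differential of $\Hd'$ is the transpose of that of $\Hd$. So we may regard a basis element of $\widetilde C(\Hd)\otimes\widetilde C(\Hd')$ as an elementary map $v\mapsto v'$. The sum of its filtration levels at $z_r$ and $z_r'$ is $(D_{v'}-D_v)(z_r)$.

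We next realize these sums as multiplicities at single points. Expose the $z_r$ across $\alpha$-curves and the $z_r'$ across $\beta$-curves, and make both diagrams nice. For each $r$, join the ends of the two exposing arcs by a band. Push the two curves along these arcs until they overlap in a bigon, and put a point $y_r$ in that bigon. Adding further bands if necessary, we may assume the result is connected.

No generator uses the new crossings, since the $\beta$-curves from $\Hd$ meet only $\alpha$-curves from $\Hd$. A domain between generators is a sum $D+D'$ of domains from the two diagrams, and its multiplicity at $y_r$ is $D(z_r)+D'(z'_r)$. If it is nonnegative of index one, then one summand is zero and the other is an empty embedded polygon. So the new complex is the tensor product, filtered at the $y_r$ as desired.

A periodic domain $(P,P')$ is nonnegative at all $y_r$ only if $P+P'\geq0$. By admissibility, this forces $P'=-P$. Lemma~\ref{lem:window} thus applies, with $\Pi_0=\{(P,-P)\}$ and $\widetilde C^+/\Pi_0=\E(\Hd)$. The statement about $\delta_i$ follows by applying $h_i$ to the first factor.

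Finally, multiplicities $-P$ on $-\Sigma$ give the same $2$-chain as multiplicities $P$ on $\Sigma$. So $(P,-P)$ is represented by one copy of an oriented surface in $M$ and a second copy, with the same orientation, in $-M$. Reversing the ambient orientation negates three Poincar\'e duals and the fundamental class, so it does not change a triple intersection number. The two contributions therefore add.
\end{proof}

% ====================================================
\section{A nonzero triple product in sutured Floer homology}
% ====================================================

We now construct a diagram with $\Pi\cong\Z^3$ and triple intersection number $\pm1$, for which $\partial_1\partial_2\partial_3$ is not a boundary in $\E(\Hd)$.

\subsection{A flat surface}

Take a genus three diagram for $T^3$ minus a ball, with $\beta_i$ homologous to $\alpha_i$. It has periodic domains $P_i$ with $\partial P_i=\alpha_i-\beta_i$, and their triple intersection number is $\pm1$.

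We can make this diagram nice by isotopies alone. Join both sides of each $\beta_i$ to the boundary by disjoint arcs missing $\bb$. Sweep the $\alpha$-curves off these arcs by finger moves across $\bb$. The open regions then lie in a disk that is cut into pieces by $\alpha$-chords, and this remains true during the algorithm of \cite{SW}. So a finger never returns to its starting region, which is the only case in which that algorithm uses a handleslide.

Make each open rectangle a unit square, with $\ba$ horizontal and $\bb$ vertical. Make each open bigon the quotient of a unit square by the half turn about its center. Extend this flat structure over a collar of $\ba\cup\bb$. On each side of each curve, cut one narrow notch in the collar, inside a blocked region and reaching the curve. Choose the notches away from each other and from the crossings. Call the resulting surface $\Omega$.

By a \emph{leaf} we mean a maximal horizontal or vertical line in $\Omega$, other than the six curves, that misses the cone points. Because of the notches, every leaf is an arc ending on $\partial\Omega$.

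Given finitely many leaves, thicken $\Omega$ slightly and close up each leaf through a band of its own. Horizontal leaves become additional $\alpha$-curves, and vertical leaves become additional $\beta$-curves. When there are equally many of each, we obtain a nice diagram. Its periodic domains are still generated by the $P_i$, with the same triple intersection number.

A \emph{chart} is a Euclidean rectangle, or the quotient of one by a half turn, in a slight flat enlargement of $\Omega$ with the notches filled in. Fix $\varepsilon>0$ so that any three subsets of $\Omega$ of diameter less than $\varepsilon$ lie in the interior of a disjoint union of charts. A \emph{small polygon} is an embedded rectangle or bigon in $\Omega$, with horizontal and vertical sides, of diameter less than $\varepsilon$. It need not be empty.

\begin{lemma}\label{lem:loops}
For each $i$ there is a finite set of leaves with the following property. The diagram formed by these leaves, $\alpha_i$ and $\beta_i$ has a cyclic sequence of generators in which consecutive terms differ by plus or minus a small polygon. The signed sum of these polygons is $n_iP_i$ for some $n_i>0$. The three sets of leaves can be taken disjoint and in general position.
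\end{lemma}

\begin{proof}
Start with a fine generic grid of leaves. We first work with configurations of particles at crossings, allowing many particles on one leaf. A polygon acts by removing particles at its initial corners and adding particles at its terminal corners.

Put one particle on $\alpha_i$, at a crossing with a vertical leaf. Move it once around $\alpha_i$, using small rectangles with one side on $\alpha_i$ and three sides on leaves. At a notch, use the other side of the curve. Do the same with one particle on $\beta_i$, choosing both directions according to $\partial P_i$.

The signed sum of these rectangles differs from $P_i$ by a domain whose boundary lies on leaves. That domain is a signed sum of open regions of the grid of leaves, and these are small polygons. Apply them in any order. If we start with enough particles at every crossing of two leaves, no particle number becomes negative. We end with the configuration we started from.

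Now replace each leaf by as many close parallel copies as it has particles. A configuration then lifts to a generator, and each move lifts to a small polygon between generators. One passage through the sequence may end at a different lift. There are finitely many lifts, so repeating the sequence produces a cycle, say of $n_i$ passages. Its total domain is periodic and has the same coefficients on the six closed curves as $n_iP_i$. Hence it equals $n_iP_i$.
\end{proof}

Let $\Hd$ consist of the six curves and all three sets of leaves. Let $\x_0$ be the union of the three initial generators.

We may also add stationary points to $\x_0$, each with two new leaves of its own. A stationary point at $p$ changes $\operatorname{ind}(P)$ by $2P(p)$. The index is even on $\Pi$, and the functionals $P\mapsto P(p)$ span $\operatorname{Hom}(\Pi,\Z/2)$. So we can arrange that $\operatorname{ind}(P)$ is always divisible by $4$.

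\subsection{Bruhat intervals}

Call a pair $v\leq v'$ in $\Po$ \emph{small} if $D_{v'}-D_v$ is supported in a union of three small polygons. Any pair lying between the members of a small pair is also small.

\begin{lemma}\label{lem:bruhat}
Let $v<v'$ be a small pair whose domain has index $\ell$. The order complex of the open interval $(v,v')$ is a sphere of dimension $\ell-2$. Within $[v,v']$, the nonzero coefficients of $\partial$ are exactly those of the covering relations.
\end{lemma}

\begin{proof}
Cover the support by disjoint charts. In a rectangular chart, consider the horizontal and vertical lines through the points of $v$. Every element of $[v,v']$ has exactly one point on each of these lines and no other point in the chart. It therefore determines a permutation $w$. The multiplicities of a domain between two such permutations are the differences of the rank functions
\[
(i,j)\longmapsto\#\{l\leq i: w(l)\leq j\}.
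\]
By the rank criterion \cite[Theorem 2.1.5]{BB}, our order is the Bruhat order or its opposite. Conversely, a permutation in the Bruhat interval has a domain supported inside that of the pair, so it comes from an element of $[v,v']$. The index of a domain is the difference in the number of inversions.

In a chart with a cone point, pass to the branched double cover. We obtain centrally symmetric permutations, and the induced order is the Bruhat order of type $B$ \cite[Section 8.1]{BB}. The index is half the sum of the index upstairs and the multiplicity at the cone point. This is the difference of the type $B$ lengths.

Thus $[v,v']$ is a Bruhat interval of length $\ell$ in a product of Coxeter groups. Its open interval is a sphere by the theorem of Bj\"orner and Wachs \cite[Theorem 2.7.7]{BB}. Its covering relations are the nonnegative domains of index one, which are the domains counted by $\partial$.
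\end{proof}

\begin{proposition}\label{prop:nonzero}
The cycle $\partial_1\partial_2\partial_3$ is not a boundary in $\E(\Hd)$.
\end{proposition}

\begin{proof}
Let $\E_s$ be the quotient complex of $\E(\Hd)$ that remembers only the coefficients of small pairs. Let $K$ be the simplicial complex of chains $v_0<\dots<v_p$ in $\Po$ such that $v_0\leq v_p$ is small. Write $\partial(v,v')$ for the coefficient of $v'$ in $\partial v$. For a $\Pi$-invariant $p$-cochain $\phi$ on $K$, define $\chi(\phi)\in\E_s$ by
\[
\chi(\phi)(v_0)=\sum_{v_0<\dots<v_p}\phi(v_0,\dots,v_p)\,\partial(v_0,v_1)\cdots\partial(v_{p-1},v_p)\,v_p .
\]
In $\chi(d\phi)$, the inner faces cancel because $\partial^2=0$, and the two outer faces give $\pm[\partial,\chi(\phi)]$. So, up to signs depending on $p$, we have a chain map $\chi\colon C^*(K/\Pi)\to\E_s$.

Filter both sides by the index of the pair $(v_0,v_p)$. Admissibility makes these filtrations finite. A pair of index $\ell$ contributes a copy of $\C$ to the associated graded complex of $\E_s$. If $\ell>0$, its contribution on the other side is the reduced cochain complex of the open interval, shifted by two. By Lemma~\ref{lem:bruhat}, this has one-dimensional cohomology. It is generated by the indicator function of a maximal chain, on which $\chi$ is nonzero. The case $\ell=0$ is immediate. Hence $\chi$ is a quasi-isomorphism.

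The functionals $h_i$ define invariant cocycles $dh_i$ on $K$, and
\[
\chi(dh_3\cup dh_2\cup dh_1)=\partial_1\partial_2\partial_3 .
\]
It remains to show that this cup product is nonzero.

Lift the three cycles of Lemma~\ref{lem:loops} to periodic sequences. After repeating terms where necessary, each sequence is an order-preserving map from the zigzag poset $Z=(\cdots<\bullet>\bullet<\bullet>\cdots)$. The three families use disjoint sets of curves. Taking unions of generators therefore gives an order-preserving map $Z^3\to\Po$, and it sends comparable pairs to small pairs.

The order complex of $Z^3$ is $\mathbb{R}^3$, so we obtain a map $T^3\to K/\Pi$. The class $dh_i$ takes the value $n_i$ on the $i$-th circle and zero on the other two. So the cup product evaluates to $\pm n_1n_2n_3\neq0$.
\end{proof}

\begin{theorem}\label{thm:example}
There is a connected sutured manifold $X$ with $H_2(X)\cong\Z^3$ and triple intersection number $\pm2$, such that $\delta_1\delta_2\delta_3$ is nonzero on $\SFH(X)$ and zero on $\SHI(X)$.
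\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:double} to $\Hd$. By Proposition~\ref{prop:nonzero}, the product $\delta_1\delta_2\delta_3$ is nonzero on the class of the identity. The instanton statement is Theorem~\ref{thm:cubic}.
\end{proof}

A boundary component of $X$ has zero triple intersection with any two classes, so it is null-homologous. Hence $\partial X$ is connected, and each $\delta_i$ is the action of a loop in $X$.

% ====================================================
\section{From the homology action to dimensions}\label{sec:dims}
% ====================================================

\subsection{Contact gluing maps}

In this section $F(M,\gamma)$ denotes either $\SHI(-M,-\gamma)$ or $\SFH(-M,-\gamma)$. We reverse the orientations of $X$ and its suture, so that Theorem~\ref{thm:example} describes $F(X)$. Identities between maps are understood up to nonzero scalars. We use the following properties of both theories.

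\begin{enumerate}[(F1)]
\item A contact structure on the complement of a sutured submanifold, with convex boundary, induces a gluing map. These maps are functorial and vanish for overtwisted structures. Contact $1$-handles and trivial bypasses induce isomorphisms.

\item Let $M$ be obtained from $(N,\gamma_0)$ by a contact $2$-handle along a curve $K$. Let $\gamma_n$ be the result of twisting $\gamma_0$ along $K$ $n$ times, in the appropriate direction, and put $V_n=F(N,\gamma_n)$. There are exact triangles
\[
V_n\longrightarrow V_{n+1}\xrightarrow{\ f_{n+1}\ }F(M)\xrightarrow{\ g_n\ }V_n ,
\]
in which $f_{n+1}$ is the gluing map. The maps $f$ and $g$ commute with the action of loops in $N$. They also commute with gluing maps, and with other maps $g$, supported away from $K$.

\item Boundary connected sum corresponds to tensor product, compatibly with these maps and with the action of loops.
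\end{enumerate}

For instantons, (F1) is in \cite{BS16,Li}. The triangle in (F2) is Floer's surgery triangle \cite[Lemma 3.21]{LY22}, and the commutation is that of disjoint $2$-handle cobordisms. Property (F3) comes from excision \cite{KM10}.

For $\SFH$, (F1) is in \cite{HKM} and (F3) is in \cite{J06}. The map of a contact $2$-handle is the inclusion of the generators that contain one distinguished crossing \cite{JZ}. That description is stated modulo $2$, but it is obtained by Heegaard moves, which apply with the orientations of Convention~\ref{conv:signs}. The quotient complex belongs to the diagram in which one curve is rerouted over a new band to avoid the crossing. This diagram presents $N$ with its suture twisted once along $K$, and $g$ is the quotient map. Several disjoint handles can be displayed in one diagram, which gives the commutation. The direction of twisting is the same in both theories, as one sees from a boundary-parallel arc in a ball.

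A bypass is a contact $1$-handle followed by a contact $2$-handle. By (F2), the rank of a bypass map, or of any map $f_n$ or $g_n$, is determined by the dimensions of $F$ on three sutured manifolds.

\subsection{The triple product as a composite}

Let $Q$ be $S^1\times S^2$ minus a ball. In both theories, $F(Q)$ is free of rank one over $\Lambda[e]$, where $e$ is the action of the circle factor; for instantons see \cite[Section 7]{Sc}.

Let $T\subset Q$ be the arc obtained by centering the ball on the knotification of the Hopf link. This knot is null-homologous and fibered, and its monodromy is one Dehn twist on a punctured torus. Its knot Floer homology has ranks $1,2,1$ \cite{OS}. Take $N$ to be the complement of $T$, and $K$ to be its meridian.

\begin{lemma}\label{lem:whitehead}
For some $n$, the Heegaard Floer groups $V_n$ and $V_{n+1}$ both have dimension $4$.
\end{lemma}

\begin{proof}
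Work first over $\mathbb{F}_2$. The knot filtration on $\widehat{CF}(S^1\times S^2)$ has one cancelling pair, of length one. Up to mirroring, the two surviving generators have filtration levels $0$ and $1$, and they lie in different Maslov gradings. The dual knot formula \cite{HKMP,HL} gives dimension $|s|+|s-2|+2$ for sutures of slope $s\neq0$. This equals $4$ for $s=1,2$.

For these two slopes, the graded Euler characteristic is $(t^s-1)(t-1)$ up to a unit \cite{FJR}. So the dimension is at least $4$ over every field, and it equals $4$ over $\C$.
\end{proof}

Fix this $n$, and suppose that the two instanton groups also have dimension $4$. Then $f=f_{n+1}$ has rank one in both theories. Its image is a $\Lambda[e]$-submodule, so for $g=g_n$ we have
\begin{equation}\label{eq:local}
\operatorname{im}f=\ker g=e\,F(Q).
\end{equation}

Let $M=X\natural Q\natural Q\natural Q$. The $i$-th copy of $Q$ gives an arc $T_i$ and an operator $e_i$. For each $i$, slide one foot of the $i$-th $S^2\times[0,1]$ handle around a loop representing $\delta_i$. This gives a diffeomorphism of $M$ taking $e_i$ to $e_i+\delta_i$. Let $T_i'$ be the image of $T_i$, perturbed so that all six arcs are disjoint.

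Let $\Theta$ be the composite of the three maps $f$ for the $T_i$, followed by the three maps $g$ for the $T_i'$.

\begin{lemma}\label{lem:theta}
Under the supposition above, $\Theta$ is zero for $\SHI$ and nonzero for $\SFH$.
\end{lemma}

\begin{proof}
By (F3) and \eqref{eq:local}, the composite of the first three maps has image $e_1e_2e_3F(M)$. The composite of the last three has kernel $\sum_i(e_i+\delta_i)F(M)$. The quotient by this kernel is $F(X)$, with $e_i$ acting as $-\delta_i$. So $\Theta=0$ exactly when $\delta_1\delta_2\delta_3=0$ on $F(X)$. Now use Theorem~\ref{thm:example}.
\end{proof}

\subsection{Replacing handles by bypasses}

The six factors of $\Theta$ commute. We replace them, one at a time, by composites of bypass maps.

Consider one of the six arcs, with the notation of (F2). There are two bypass maps $\psi_\pm\colon V_n\to V_{n+1}$, attached in thin annuli parallel to $K$. Both bypasses become trivial once the handle is attached, so
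\begin{equation}\label{eq:psipm}
f_{n+1}\psi_\pm=f_n,\qquad \psi_\pm g_n=g_{n+1}.
\end{equation}
A product $\psi_+^i\psi_-^j$ can be realized by disjoint bypass arcs, using disjoint annuli.

Our arc is null-homologous. In the instanton theory, a Seifert surface gives $\Z$-gradings on the $V_n$, which we may normalize so that $\psi_+$ has degree $0$ and $\psi_-$ has degree $1$ \cite[Section 3.2]{LY22}. By tubing the surface along the other five arcs to their ends, we make it disjoint from the supports of the other factors. Those factors are then homogeneous; compare \cite[Lemma 2.2]{BLY}.

Reindex so that the factor at our arc is $f_0$ or $g_0$. Let $\Xi$ be the composite of the other factors.

\begin{lemma}\label{lem:stable}
Suppose that the composite of $\Xi$ with this factor is zero for $\SHI$ and nonzero for $\SFH$. Then the same is true with the factor replaced by a suitable $\Psi=\psi_+^{n-j}\psi_-^j$.
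\end{lemma}

\begin{proof}
We take $\Psi\colon V_0\to V_n$ in the case of $f_0$, and $\Psi\colon V_{-n}\to V_0$ in the case of $g_0$. By \eqref{eq:psipm}, we have $f_0=f_n\Psi$ or $g_0=\Psi g_{-n}$. So the Heegaard Floer composite is nonzero for every choice of $\Psi$. For the rest of the proof we work with instantons.

\emph{The case of $f_0$.} Let $V_n$ and $F(M)$ refer to the target of $\Xi$, and put $d=\dim F(M)$. The image of $g_n$ lies in both $\psi_+^nV_0$ and $\psi_-^nV_0$. These have disjoint gradings once $n\geq n_0$, for some $n_0$. For such $n$ we have $g_n=0$, so $f_{n+1}$ is onto and $\dim V_{n+1}=\dim V_n+d$. Thus $\dim V_n=nd+O(1)$.

Suppose that $s$ and $n-s$ both exceed a suitable constant. Every homogeneous element of $V_{n_0+1}$ can be moved into $V_n(s)$ by a product of the $\psi_\pm$. By \eqref{eq:psipm}, $f_n$ maps $V_n(s)$ onto $F(M)$. Comparing dimensions, $f_n$ is injective on $V_n(s)$ for all but a bounded number of $s\in[0,n]$.

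Choose $n$ and $j$ so that $\Psi$ takes every grading of $V_0$ to such an $s$. Then $\Psi$ kills every homogeneous element of $\ker f_0$. The image of $\Xi$ is spanned by such elements, so $\Psi\Xi=0$.

\emph{The case of $g_0$.} Now let the groups refer to the source of $\Xi$. For large $n$, each homogeneous element of $V_{-n}$ is killed by $\psi_+^n$ or by $\psi_-^n$, for grading reasons. Hence $f_{-n}=0$ and $g_{-n-1}$ is injective, and $\dim V_{-n}=nd+O(1)$.

Fix $n_0$ with $g_{-n_0}$ injective. If $-s$ and $n+s$ both exceed a suitable constant, then every homogeneous component of $g_{-n_0}$ factors through the component of $g_{-n}$ in degree $s$. That component is therefore injective. Comparing dimensions, it is bijective for all but a bounded number of $s\in[-n,0]$.

Choose $n$ and $j$ so that every degree that $\Psi$ takes to a grading of $V_0$ is such an $s$. Then the image of $\Psi$ is spanned by homogeneous components of elements of $\operatorname{im}g_0$. The homogeneous map $\Xi$ kills these, so $\Xi\Psi=0$.
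\end{proof}

\subsection{Merging bypasses}

\begin{lemma}\label{lem:merge}
Let $a_1,\dots,a_l$ be disjoint bypass arcs on a connected sutured manifold $Z$, with $l\geq2$. There is a connected sutured manifold with $l-1$ disjoint bypass arcs such that, in either theory, the two composite bypass maps have the same rank.
\end{lemma}

\begin{proof}
Let $D_1,D_2$ be disk neighborhoods of $a_1,a_2$. The suture meets each $\partial D_i$ in six points. Attach a tube $D^2\times[0,1]$ along $D_1\cup D_2$, matching points labelled $1,\dots,6$ so that the signs of the regions agree.

A crossingless diagram $E$ on the side of the tube, together with the suture outside the disks, defines a sutured manifold $Z[E]$. A pair $(p,q)$ of crossingless matchings on $D_1,D_2$ defines $Z(p,q)$, without the tube. If $E$ has two through strands, then $Z[E]$ is some $Z(p,q)$ with a contact $1$-handle. We then call $(p,q)$ the \emph{state} of $E$. The five matchings are
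\begin{gather*}
x=\{12,34,56\},\qquad y=\{23,45,61\},\\
p_1=\{14,23,56\},\qquad p_2=\{25,34,61\},\qquad p_3=\{36,45,12\}.
\end{gather*}
The $p_i$ have Euler class zero and form a bypass triangle. The matchings $x$ and $y$ have opposite nonzero Euler classes.

Consider a gluing map, supported in the tube, from a state $(p,q)$ to a state $(p',q')$. If its contact structure is tight, cut it along a convex meridian disk. We get the unique tight structures on two balls, from $p$ to $p'$ and from $q$ to $q'$. So the map is zero unless the Euler classes agree. When the structure is tight, the map is a product of two factors, each an identity or a bypass.

Tightness can be tested in the case where $Z$ is a pair of balls. There $Z[E]$ is a ball, and $F(Z[E])$ is $\C$ if the suture is connected and zero otherwise.

Suppose that $E$ has four through strands. Decomposing along the two orientations of the meridian disk gives two states $A$ and $B$, whose Euler classes on $D_1$ differ. The bypass arcs across the first three strands and across the last three give triangles $A\to E\to B$ and $B\to E\to A$. Test with a pair of balls for which $A$ has connected sutures. Then $F(B)=0$, so the composite $A\to E\to A$ is nonzero, and its contact structure is tight. It is therefore an isomorphism for every $Z$. The same holds for $B$. Thus these gluing maps split $F(Z[E])$ as $F(A)\oplus F(B)$.

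Now take the tube with six parallel strands, and a bypass arc across strands $1,2,3$. The other two diagrams $E,E'$ in its triangle have four through strands. Their states are
\[
E:\ (p_3,p_1),\ (x,y);\qquad\qquad E':\ (p_1,p_3),\ (y,x).
\]
Let $a'$ be the bypass arc joining these two diagrams. By Euler classes, only one of the four matrix entries of its map can be nonzero, namely the entry between $(p_3,p_1)$ and $(p_1,p_3)$.

Test by capping off both ends with $p_2$. The six parallel strands then form three circles, so exactness forces this entry to be nonzero. It is therefore the product of a bypass on $D_1$ and a bypass on $D_2$.

Choose the labels so that the source state of this entry is the original suture of $Z$. We can do this while matching signs, because a half turn preserves each $p_i$ and exchanges the signs. The map for $a'$ is then the composite of the maps for $a_1$ and $a_2$, extended by zero. The splittings commute with the maps for $a_3,\dots,a_l$, and the lemma follows.
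\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:final}
The dimensions of $\SHI$ and $\SFH$ differ for some connected balanced sutured manifold.
\end{theorem}

\begin{proof}
If they differ for one of the two manifolds in Lemma~\ref{lem:whitehead}, we are done. Otherwise, Lemma~\ref{lem:theta} gives a composite of six maps that is zero for $\SHI$ and nonzero for $\SFH$. Six applications of Lemma~\ref{lem:stable} give a composite of disjoint bypass maps with the same property. Repeated use of Lemma~\ref{lem:merge} gives a single bypass map $F(M_0)\to F(M_1)$ with this property.

Let $M_2$ be the third manifold in its exact triangle. Then
\[
\dim F(M_2)=\dim F(M_0)+\dim F(M_1)
\]
holds for instanton homology and fails for Heegaard Floer homology. So the dimensions differ for one of $M_0,M_1,M_2$.
\end{proof}

\begin{corollary}\label{cor:knots}
There are a closed $3$-manifold $Y$ and a knot $K\subset Y$, with a Seifert surface $S$ of genus $g$, such that
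\[
\dim \mathit{KHI}(Y,K,[S],g)\neq\dim\widehat{\mathit{HFK}}(Y,K,[S],g).
\]
\end{corollary}

\begin{proof}
Let $(M,\gamma)$ be as in Theorem~\ref{thm:final}. Attach contact $1$-handles until the suture is connected and $R_\pm(\gamma)$ have positive genus. Gluing $R_+(\gamma)$ to $R_-(\gamma)$ gives a knot exterior whose decomposition along a Seifert surface is $(M,\gamma)$. In both theories, the summand in Alexander grading $g$ is the homology of the decomposed manifold \cite[Theorem 1.5]{J08}, \cite[Section 7]{KM10}.
\end{proof}

\end{document}
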